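\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Cl}{Claim}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\newcommand\psp{\mathrm{PSPACE}}
\newcommand\ppad{\mathrm{PPAD}}
\newcommand\NE{\mathrm{NE}}
\newcommand\out{\mathit{out}}
\newcommand\ep{\varepsilon}
\newcommand\nul{\varnothing}
\newcommand\sset{\subseteq}
\newcommand\bj{{\bar\jmath}}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\dist{dist}

\title{The complexity of strategic stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the computational complexity of strategic stability in two-player games. Finding an equilibrium that belongs to a stable set in the sense of Mertens is $\psp$-complete, and so is deciding whether an outside option is a stable outcome. Both problems remain hard for extensive games with generic payoffs. Moreover, the search problem is $\psp$-hard for \emph{every} solution concept that meets three of the requirements of Kohlberg and Mertens: existence, connectedness, and iterated dominance. For comparison, finding a Nash, perfect, or proper equilibrium is $\ppad$-complete.
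\end{abstract}

\section{Introduction}

Strategic stability goes back to Kohlberg and Mertens \cite{KM}, who drew up a list of requirements that a theory of self-enforcing play should meet. Among them are that every game has a solution, that a solution is a connected set of Nash equilibria, and that a solution survives the iterated deletion of dominated strategies. Their own proposal, the minimal sets of equilibria that are robust against trembles, violates some of the requirements, including connectedness. The reformulation by Mertens \cite{M1,M2} satisfies all of them. Related notions include the stable sets of Hillas \cite{Hil}, essential components, and components of nonzero index \cite{Rit}. For generic extensive games, Govindan and Wilson \cite{GW12,GW25} derived Mertens's notion from decision-theoretic axioms. They also note that verifying stability is ``a forbidding task'' \cite{GW25}.

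The complexity of refinements that select single equilibria is by now well charted. Finding a Nash equilibrium of a bimatrix game is $\ppad$-complete \cite{DGP,CDT}. It is no harder to find a proper, hence perfect, equilibrium (S\o rensen \cite{Sor}) or a quasi-strict one (Hansen and Nie \cite{HN}). Finding an equilibrium of positive index in a nondegenerate game is $\mathrm{PPADS}$-complete (Kontogiannis et al.\ \cite{KPPY}). Recognizing a perfect or proper equilibrium is NP-hard for three players (Hansen, Miltersen, and S\o rensen \cite{HMS}). Closest to our topic, Goldberg, Papadimitriou, and Savani \cite{GPS} showed that it is $\psp$-complete to find the equilibrium reached by certain path-following \emph{procedures}, such as the tracing procedure and the Lemke--Howson algorithm. This gives no lower bound for stability, where any stable equilibrium is an acceptable answer. In a nondegenerate bimatrix game, for example, all equilibria are stable.

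Work on the computation of stable sets has produced finite algorithms. Wilson \cite{Wil} computes sets with a weaker property, called simple stability. Jansen and Vermeulen \cite{JV,VJ} compute stable sets of both kinds in bimatrix games by linear programming and exhaustive enumeration. Govindan and Wilson \cite{GW02} describe the maximal stable sets, and Balthasar \cite{Bal} computes the index of a component. To our knowledge, the complexity of finding a stable equilibrium has remained open, with no lower bound beyond the $\ppad$-hardness inherited from Nash equilibria.

We show that the problem is $\psp$-complete for two players. The same holds for finding a point of an essential component or of a component of nonzero index, and for computing the index of a component. The lower bound tolerates a constant error. It also does not depend on any particular definition of stability, as it follows from the three requirements mentioned at the outset. Connectedness cannot be omitted, since an element of some stable set in the original sense of \cite{KM} can be found within the polynomial hierarchy. Finally, the hardness is not caused by ties between the payoffs in a game tree. It persists on open sets of extensive games, where it is $\psp$-complete even to decide whether a given outcome is stable.

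The starting point is the idea by which Je\v r\'abek \cite{Jer} proved that admissibility in \L ukasiewicz logic is $\psp$-complete. He lays out the configuration graph of a polynomial-space machine as a polyhedron with a short piecewise linear description, so that a property of connected components decides acceptance. Two new difficulties arise for games. The polyhedron has to consist of fixed points of a continuous map, which brings in further fixed points that we cannot describe. Also, we do not get to choose the component, so every point of every stable set must reveal the answer. We deal with both by means of a parameter $p\in[0,1]$, arranged so that exactly one component extends from $p=0$ to $p=1$.

Section~\ref{sec:prel} collects definitions. Section~\ref{sec:stable} describes stable sets by means of a graph of polytopes and derives the upper bounds. The main lower bound is proved in Section~\ref{sec:hard}, and its version for generic extensive games in Section~\ref{sec:generic}. Section~\ref{sec:concl} lists some remaining questions.

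\section{Preliminaries}\label{sec:prel}

We call a search problem \emph{$\psp$-hard} if every language in $\psp$ can be decided in polynomial time with one call to an arbitrary solver for it. It is \emph{$\psp$-complete} if, in addition, a solution of polynomial length can be found in polynomial space. Numbers in inputs are rational, and size means bit size. We use the following standard bounds (see \cite[Ch.~10]{Sch}).

\begin{Lem}\label{lem:lp}
There is a polynomial $q$ with the following properties, in any dimension at most $s$.
\begin{enumerate}
\item A polytope defined by inequalities of size at most $s$ has vertices of size at most $q(s)$. A cone generated by vectors of size at most $s$ is defined by inequalities of size at most $q(s)$.
\item An infeasible system of nonstrict linear inequalities of size at most $s$ remains infeasible if each of them is relaxed by $2^{-q(s)}$.\qed
\end{enumerate}
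\end{Lem}

A \emph{game} is a bimatrix game $G=(A,B)$, where player 1 chooses a row and player 2 a column. Let $\Sigma$ be the set of mixed profiles $\sigma=(x,y)$, and $\NE(G)\sset\Sigma$ the set of Nash equilibria. A \emph{component} is always a connected component. A \emph{solution concept} assigns to each game a family of nonempty subsets of $\NE(G)$, called its solutions. The three requirements from \cite{KM} that concern us are:
\begin{itemize}
\item[(E)] Every game has a solution.
\item[(C)] Every solution is connected.
\item[(D)] If $G'$ arises from $G$ by deleting a weakly dominated pure strategy, then every solution of $G$ includes a solution of $G'$.
\end{itemize}

A \emph{tremble} is a vector $\eta\ge0$, indexed by the pure strategies of both players, whose entries sum to at most $1$ for each player.\footnote{Some authors require the two sums to be equal. The trembles used in our lower bounds have this property, and the arguments of Section~\ref{sec:stable} work under either convention.} Let $T$ be the polytope of trembles, $d=\dim T$, and $T_\ep=\ep T$. We write $\eta\gg0$ if all entries of $\eta$ are positive. A profile $\sigma$ is an \emph{$\eta$-equilibrium} if $\sigma\ge\eta$ and every pure strategy $s$ with $\sigma_s>\eta_s$ is a best reply to $\sigma$. Let $E\sset T\times\Sigma$ be the set of such pairs $(\eta,\sigma)$, and $\pr\colon E\to T$ the projection. For $X\sset E$, put
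\[X_\ep=X\cap\pr^{-1}(T_\ep),\qquad\partial X_\ep=X\cap\pr^{-1}(\partial T_\ep).\]

A closed set $R\sset\NE(G)$ is \emph{robust} if every neighbourhood of $R$ contains an $\eta$-equilibrium for all sufficiently small $\eta$. (By compactness, it makes no difference if only $\eta\gg0$ are considered.) A minimal robust set is \emph{KM-stable}. Following Mertens, $R$ is \emph{stable} if there is a closed $X\sset E$ such that $X_0=\{0\}\times R$ and
\begin{itemize}
\item[(S1)] for every neighbourhood $V$ of $X_0$ in $X$, the set $V\smallsetminus\partial X_1$ has a component whose closure is a neighbourhood of $X_0$ in $X$;
\item[(S2)] for all sufficiently small $\ep>0$, the map $\pr\colon(X_\ep,\partial X_\ep)\to(T_\ep,\partial T_\ep)$ is nonzero in \v Cech cohomology with rational coefficients.
\end{itemize}

\begin{Thm}[Kohlberg and Mertens \cite{KM}, Mertens \cite{M1,M2}]\label{thm:mertens}
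KM-stable sets satisfy \textup{(E)} and \textup{(D)}. Stable sets satisfy \textup{(E)}, \textup{(C)}, and \textup{(D)}. They are robust, and their elements are perfect equilibria, hence pairs of mixed strategies that are not weakly dominated.\qed
\end{Thm}

A component of $\NE(G)$ is \emph{essential} if each of its neighbourhoods contains an equilibrium of every game with payoffs sufficiently close to $G$. Essential components are robust, as a tremble amounts to a small change of payoffs.

A game is \emph{nondegenerate} if no mixed strategy with support of size $k$ has more than $k$ pure best replies. In such a game, the two supports of an equilibrium have the same size $k$, and the equilibrium is the unique solution of the linear indifference equations for these supports. If all payoffs are made positive, its \emph{index} is the sign of $(-1)^{k+1}\det A'\det B'$, where $A',B'$ are the restrictions of $A,B$ to the supports \cite{Sha}. The index of a component of an arbitrary game is the sum of the indices of the nearby equilibria of any sufficiently close nondegenerate game. The indices of all components add up to $1$, and components of nonzero index are essential \cite{Rit}.

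\section{Stable sets of bimatrix games}\label{sec:stable}

The polyhedral descriptions in this section are close to those of \cite{GW02,JV,VJ}. We include proofs because we need to control the space used. The lower bounds can be read independently.

Let $I,J$ range over sets of pure strategies containing at least one strategy of each player. Let $E_I$ be the set of $(\eta,\sigma)\in T\times\Sigma$ such that $\sigma\ge\eta$, all $s\in I$ are best replies to $\sigma$, and $\sigma_s=\eta_s$ for $s\notin I$. Put $N_I=\{\sigma:(0,\sigma)\in E_I\}$. These sets are polytopes, and
\[E=\bigcup_IE_I,\qquad\NE(G)=\bigcup_IN_I.\]

The $E_I$ can be viewed as faces of a single polytope. Fix an integer $b$ larger than all payoffs, and let $Q$ consist of all $(\ep,\eta,\sigma,\alpha,\beta)$ such that
\[0\le\ep\le1,\quad\eta\in T_\ep,\quad\sigma=(x,y)\in\Sigma,\quad\sigma\ge\eta,\quad Ay\le\alpha\mathbf1,\quad B^{\mathsf T}x\le\beta\mathbf1,\quad\alpha,\beta\le b.\]
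Write $Q_\ep$ for the slice of $Q$ at height $\ep$. Letting $\alpha,\beta$ be the best-reply payoffs embeds $E_\ep$ in $Q_\ep$ so that each $(E_I)_\ep$ becomes a face. By Lemma~\ref{lem:lp}, we can compute a number $\ep_0>0$ smaller than all positive heights of vertices of $Q$. It has two properties.
\begin{itemize}
\item[(a)] If $(E_I\cap E_J)_{\ep_0}\ne\nul$, then $N_I\cap N_J\ne\nul$. Indeed, the corresponding face of $Q$ has a vertex of height at most $\ep_0$, hence of height $0$.
\item[(b)] The faces of $Q_\ep$, identified with their sets of tight inequalities, are the same for all $\ep\in(0,\ep_0]$. Indeed, the relative interior of a face of $Q$ meets $Q_\ep$ iff the face has vertices of both zero and positive height.
\end{itemize}

Call a polytope in $T\times\Sigma$ \emph{live} if it contains a point with $\eta=0$ and a point with $\eta\gg0$. The \emph{tremble graph} of $G$ has as vertices the sets $I$ for which $E_I$ is live, with an edge between $I$ and $J$ if $E_I\cap E_J$ is live. For a component $K$ of this graph, put $X^K=\bigcup_{I\in K}E_I$ and $R^K=\bigcup_{I\in K}N_I$. We say that $K$ is \emph{good} if $X^K$ satisfies (S2).

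\begin{Lem}\label{lem:graph}
If $K$ is good, then $R^K$ is stable. Every stable set is included in $R^K$ for some good $K$.
\end{Lem}
\begin{proof}
For the first part we check (S1). A neighbourhood of $X^K_0$ in $X^K$ includes $X^K_\ep$ for some $\ep\in(0,1)$. The set $X^K_\ep\smallsetminus\partial X^K_1$ is the union of the nonempty convex sets $(E_I)_\ep\cap\{\eta\gg0\}$, $I\in K$. Each is dense in $(E_I)_\ep$, and two of them intersect when their indices are adjacent. Thus the union is connected and dense in $X^K_\ep$.

Conversely, let $X$ witness that $R$ is stable, and let $W$ be the component given by (S1) for $V=X_{\ep_0}$. By (a), the finitely many closed sets $X^K$ induce a partition of $E_{\ep_0}\cap\{\eta\gg0\}$. Hence $W$, together with its closure, lies in one $X^K$. It follows that $X_\ep\sset X^K_\ep$ for small $\ep$, and in particular $R\sset R^K$. The map in (S2) for $X$ factors through the one for $X^K$, so $K$ is good.
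\end{proof}

Let $D_I$ denote the cone generated by $\pr(E_I)$.

\begin{Lem}\label{lem:robust}
A closed set $R\sset\NE(G)$ is robust iff the cones $D_I$ with $N_I\cap R\ne\nul$ cover $T$. If they do not, they miss a rational tremble of size polynomial in the size of $G$.
\end{Lem}
\begin{proof}
The union of those $E_I$ for which $N_I\cap R=\nul$ is compact and disjoint from $\{0\}\times R$. It is therefore disjoint from $T_\ep\times U$ for some $\ep>0$ and some neighbourhood $U$ of $R$. If $R$ is robust, the projections of the remaining $E_I$ thus contain all small trembles, and their cones cover $T$.

Conversely, let $\sigma\in N_I\cap R$. Since $\pr(E_I)$ is a polytope containing $0$, it includes $D_I\cap T_\ep$ for some $\ep>0$. If $0<\tau<1$ and $\eta\in D_I\cap T_{\tau\ep}$, choose $(\eta/\tau,\sigma')\in E_I$. By convexity, $(1-\tau)\sigma+\tau\sigma'$ is an $\eta$-equilibrium, and it is close to $R$ when $\tau$ is small. So $R$ is robust if the cones cover $T$.

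Finally, the uncovered part of $T$ is relatively open. If it is nonempty, it includes an open cell of the arrangement cut out in $T$ by the inequalities defining the cones. The barycentre of $d+1$ affinely independent vertices of this cell has polynomial size by Lemma~\ref{lem:lp}.
\end{proof}

\begin{Thm}\label{thm:upper}
Given $G$, the following can be done in polynomial space.
\begin{enumerate}
\item Enumerate polytopes $N_I$ whose union is the union of all stable sets.
\item Decide whether the component of a given equilibrium includes a stable set, and whether it is robust.
\item Compute the index of the component of a given equilibrium.
\end{enumerate}
In particular, we can find in polynomial space a rational point of a stable set, and a rational point of a component of nonzero index.
\end{Thm}
\begin{proof}
Vertices and edges of the tremble graph are recognized by linear programming, so reachability in it is in $\psp$ by Savitch's theorem. The same goes for the intersection graph of the nonempty $N_I$, whose components correspond to those of $\NE(G)$.

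(i) By Lemma~\ref{lem:graph}, it suffices to test whether a component $K$ is good. We apply small-space linear algebra to an exponentially large complex, as B\"urgisser and Cucker \cite{BC} do for Betti numbers.

Let $0<\ep\le\ep_0$. For a nonempty face $F$ of $Q_\ep$ lying in $X^K_\ep$, let $g(F)$ be the least face of $T_\ep$ that includes $\pr(F)$. The set $\partial X^K_\ep$ is the union of the faces $F$ with $g(F)\ne T_\ep$. As $g$ is monotone, it induces a simplicial map between the barycentric subdivisions of $(X^K_\ep,\partial X^K_\ep)$ and $(T_\ep,\partial T_\ep)$. Both this map and $\pr$ send each $F$ into the convex set $g(F)$, so they are homotopic as maps of pairs. By (b), the simplicial map does not depend on $\ep$.

We may replace cohomology by homology, and only degree $d$ matters. Let $\partial_d$ be the boundary matrix on relative $d$-chains of the source, and $g_d$ the matrix of the chain map. The target has no simplices of dimension $d+1$. Hence $K$ is good iff $\ker\partial_d\nsubseteq\ker g_d$, that is, iff appending the rows of $g_d$ to $\partial_d$ increases the rank. The rows and columns of these matrices are indexed by chains of at most $d+1$ faces, which have descriptions of polynomial length. Their entries lie in $\{0,\pm1\}$ and are computable in polynomial space. The rank of an integer matrix of size $N$ is computable in space $O(\log^2N)$ \cite{ABO}, so the whole test takes polynomial space.

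(ii) The first question is answered by (i), since stable sets are connected. For the second, run through all trembles of polynomial size and all $I$, using Lemma~\ref{lem:robust}.

(iii) We use a lexicographic perturbation, as in \cite{Bal}. Make all payoffs positive. Add $\tau^i$ to the payoffs of player 1 in row $i$, and $\tau^j$ to those of player 2 in column $j$, where $i,j\ge1$. The new game is nondegenerate for all small $\tau>0$. Indeed, a strategy with support of size $k$ and $k+1$ best replies yields a solution of $k+2$ linear equations in $k+1$ unknowns, where $\tau$ occurs only on the right-hand sides. A linear dependence among the left-hand sides then gives one of finitely many nontrivial polynomial equations for $\tau$.

For each $I$, the candidate equilibrium with support $I$, its payoffs, and the two determinants are polynomials in $\tau$ computable in polynomial time. So we can decide whether it is an equilibrium for all small $\tau>0$, and compute its index. If it is an equilibrium, it converges to a point of $N_I$. It remains to add up the indices over those $I$ for which $N_I$ lies in the given component.
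\end{proof}

Without connectedness, no reachability problem arises.

\begin{Thm}\label{thm:km}
An element of some KM-stable set of a given game can be found in polynomial time with a $\Sigma^p_2$ oracle.
\end{Thm}
\begin{proof}
Encode rational profiles by integers, and let $R_t$ be the finite set of equilibria with code at most $t$. For some $t$ of polynomial size, $R_t$ meets every nonempty $N_I$. It is then robust by Lemma~\ref{lem:robust}, because $\NE(G)$ is. By the same lemma, $R_t$ is robust iff for every $\eta\in T$ of polynomial size there are $I$ and $\sigma\in N_I\cap R_t$ such that $\eta\in D_I$. This is a $\Pi^p_2$ condition, so binary search finds the least $t$ for which it holds. The equilibrium with code $t$ belongs to every robust subset of $R_t$, and in particular to a minimal one.
\end{proof}

\section{$\psp$-completeness}\label{sec:hard}

Fix a language $L\in\psp$. We first turn a computation on input $w$ into an exponentially long arc of fixed points, isolated from all other fixed points. We then use the result of the computation to cut the fixed point set into pieces, only one of which can contain a solution. The last step is a translation into a game.

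We start with a convenient form of the computation.

\begin{Lem}\label{lem:rev}
Given $w$, we can compute in polynomial time numbers $n,k\ge3$ (in unary) and Boolean circuits $S,P\colon\{0,1\}^n\to\{0,1\}^n$ such that the sequence $c_{-1}=c_0=0^n$, $c_{i+1}=S(c_i)$ $(i\ge0)$ has the following properties for $0\le i\le2^k$.
\begin{enumerate}
\item $P(c_i)=c_{i-1}$.
\item If $w\in L$, the second bit of $c_i$ is $0$, and its first bit is $1$ whenever $i\ge2^{k-2}$. If $w\notin L$, the same holds with the two bits interchanged.
\end{enumerate}
\end{Lem}
\begin{proof}
By \cite{Ben,LMT}, $L$ is decided in polynomial space by a deterministic Turing machine in which every configuration has at most one predecessor. Choose $k$ so that it halts on $w$ within $2^{k-2}$ steps. Extend configurations with a $(k+1)$-bit counter, initially $0$. Let $S$ make a step of the machine, or increment the counter if the machine has halted. Let $P$ decrement the counter if it is positive, and otherwise undo a step, leaving the initial configuration fixed. Use an encoding whose first two bits indicate the accepting and the rejecting state, and add the code of the initial configuration bitwise modulo $2$ to all codes.
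\end{proof}

A \emph{linear circuit} is a sequence of gates $\max\{0,\ell\}$, where $\ell$ is an affine function of the inputs and of earlier gates with integer coefficients. Such circuits can express minima, maxima, and absolute values. Using the \L ukasiewicz connectives $1-a$ and $\max\{0,a+b-1\}$, we extend $S$ and $P$ to maps $[0,1]^n\to[0,1]^n$ computed by linear circuits. Put $M=2^k$. Minima of vectors and scalars are taken coordinatewise.

The next lemma is our counterpart of the embedding of configurations in \cite{Jer}. Long paths have also been encoded in Brouwer functions in \cite{HPV,GPS}. Here we only need to control the function near the path.

\begin{Lem}\label{lem:arc}
Given $w$, we can construct in polynomial time a linear circuit for a map $\Phi\colon[0,1]^{2n}\times[0,M]\to[0,1]^{2n}$ such that, for some continuous $\gamma\colon[0,M]\to[0,1]^{2n}$:
\begin{enumerate}
\item $\Phi(z,0)=\gamma(0)=0$ for all $z$.
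\item $\Phi(z,s)=\gamma(s)$ whenever $\|z-\gamma(s)\|_\infty\le1/3$.
\item If $w\in L$, then $\gamma_2(s)=0$ for all $s$, and $\gamma_1(s)=1$ for $s\ge M/2$. If $w\notin L$, the same holds with $\gamma_1$ and $\gamma_2$ interchanged.
\end{enumerate}
\end{Lem}
\begin{proof}
View $z$ as a pair of registers $z',z''\in[0,1]^n$, which advance in turns. Define $\gamma$ at integers by
\begin{align*}
\gamma(4i)&=(c_{2i},c_{2i-1}),\\
\gamma(4i+1)=\gamma(4i+2)&=(c_{2i},c_{2i+1}),\\
\gamma(4i+3)&=(c_{2i+2},c_{2i+1}),
\end{align*}
and interpolate linearly. Then (iii) follows from Lemma~\ref{lem:rev}.

Let $\tilde z=\min\{1,\max\{0,3z-1\}\}$. This rounds $[0,1/3]$ to $0$ and $[2/3,1]$ to $1$. Put
\begin{align*}
\Psi_0(z)&=(\tilde z',P(\tilde z')),&\Psi_1(z)&=(\tilde z',S(\tilde z')),\\
\Psi_2(z)&=(P(\tilde z''),\tilde z''),&\Psi_3(z)&=(S(\tilde z''),\tilde z'').
\end{align*}
For each integer $j\in[0,M]$, the register read by $\Psi_{j\bmod4}$ has a constant Boolean value along $\gamma$ on $[j-1,j+1]\cap[0,M]$. Consequently,
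\begin{equation}\label{eq:psi}
\Psi_{j\bmod4}(z)=\gamma(j)\qquad\text{if }|s-j|\le1\text{ and }\|z-\gamma(s)\|_\infty\le1/3.
\end{equation}

For $r=0,\dots,3$, let $h_r(s)=\max\{0,1-\dist(s,r+4\mathbb Z)\}$, so that $\sum_rh_r=1$. On $[0,M]$, each $h_r$ has a linear circuit with $O(k)$ gates. Start with $t=s+4-r\in[0,2^{k+1}]$, and replace $t$ by $|t-2^i|$ for $i=k,k-1,\dots,2$. This preserves $\dist(t,4\mathbb Z)$ and ends with $t\in[0,4]$, at which point $h_r(s)=\max\{0,|t-2|-1\}$. Now define
\[\Phi(z,s)=\min\Bigl\{s,\ \sum_{r=0}^3\min\{\Psi_r(z),h_r(s)\}\Bigr\}.\]
Its values lie in $[0,1]^{2n}$, and (i) is clear. For (ii), let $s\in[j,j+1]$. Only the terms with $r\equiv j,j+1\pmod4$ can be nonzero. By \eqref{eq:psi}, their sum is $(j+1-s)\gamma(j)+(s-j)\gamma(j+1)=\gamma(s)$. The outer minimum has no effect, since every coordinate of $\gamma(s)$ is at most $s$.
\end{proof}

By a \emph{system} we mean a list of equations
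\[v_j=\max\{0,\ell_j(v,p)\},\qquad j=1,\dots,m,\]
where each $\ell_j$ is affine with integer coefficients, and the coefficient of $v_i$ in $\ell_j$ is nonpositive for $i\ge j$. Let $Z\sset\mathbb R^m\times[0,1]$ be the set of its solutions $(v,p)$. It is compact, as $v_1,v_2,\dots$ can be bounded in turn. A subset of $Z$ \emph{spans} if it meets both $\{p=0\}$ and $\{p=1\}$. We write $u$ for the variable $v_1$.

\begin{Lem}\label{lem:span}
Given $w$, we can compute in polynomial time a system and a rational point $\zeta\in Z$ such that $Z$ has exactly one spanning component $Z^*$, and:
\begin{enumerate}
\item If $w\in L$, then $\zeta\in Z^*$, and $u\le3/2$ on $Z^*$.
\item If $w\notin L$, then $\zeta\notin Z^*$, and $u\ge9/2$ on $Z^*$. Moreover, no component of $Z$ meets both $\{p=0\}$ and $\{u=3\}$.
\end{enumerate}
\end{Lem}
\begin{proof}
For $u\in[0,6]$ and $z\in[0,1]^{2n}$, put $b_i(u)=\max\{0,1-|u-i|\}$ and
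\begin{align*}
s(u)&=M\bigl(b_2(u)+b_4(u)\bigr),\\
\varphi(u,z)&=b_0(u)-\min\{z_1,b_2(u)\}+\min\{z_2,b_4(u)\}-b_6(u).
\end{align*}
Thus the computation is run forwards and backwards as $u$ goes through $[1,3]$, and once more as it goes through $[3,5]$. For $p\in[0,1]$, consider the self-map of $[0,6]\times[0,1]^{2n}$ given by
\[F_p(u,z)=\Bigl(\min\bigl\{6,\max\{0,\ u+2\varphi(u,z)+1-2p\}\bigr\},\ \Phi(z,s(u))\Bigr).\]
Since $\varphi(0,z)=1$ and $\varphi(6,z)=-1$, there is no fixed point with $u\in\{0,6\}$. Hence the set $W=\{(u,z,p):F_p(u,z)=(u,z)\}$ is described by
\[z=\Phi(z,s(u)),\qquad|\varphi(u,z)|\le\tfrac12,\qquad p=\tfrac12+\varphi(u,z).\]
Call a point of $W$ \emph{genuine} if $z=\gamma(s(u))$, and \emph{spurious} otherwise. By Lemma~\ref{lem:arc}(ii), spurious points have $\|z-\gamma(s(u))\|_\infty>1/3$. So no component of $W$ contains points of both kinds.

A spurious point has $s(u)>0$ by Lemma~\ref{lem:arc}(i). A spurious component therefore lies either in $\{1<u<3\}$, where $p\le1/2$, or in $\{3<u<5\}$, where $p\ge1/2$. It neither spans nor meets $\{u=3\}$.

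The genuine points are parametrized continuously by the $u$ satisfying $|\varphi(u,\gamma(s(u)))|\le1/2$. Suppose $w\in L$. By Lemma~\ref{lem:arc}(iii), the third term of $\varphi$ vanishes, while $\min\{z_1,b_2(u)\}$ equals $b_2(u)$ if $b_2(u)\ge1/2$ and is less than $1/2$ otherwise. The case $w\notin L$ is symmetric. In each case the genuine points form two arcs:
\[\begin{array}{c|c|c}
&\text{arc from $p=1$ to $p=0$}&\text{other arc}\\\hline
w\in L&u\in[1/2,3/2]&u\in[5/2,11/2],\text{ with }p\le1/2\\
w\notin L&u\in[9/2,11/2]&u\in[1/2,7/2],\text{ with }p\ge1/2
\end{array}\]
Thus $W$ and its point $(u,z,p)=(1/2,0,1)$ have all the required properties.

It remains to present $W$ by a system, which we do following Mehta \cite{Meh}. Let $v_1,\dots,v_{2n+1}$ be the coordinates of $(u,z)$, with upper bounds $e_1=6$ and $e_i=1$ for $i>1$. Take a linear circuit with inputs $u,z,p$ that has, for each $i$, a gate computing $e_i-F_p(u,z)_i$. Introduce one further variable for each gate, in order, with the definition of the gate as its equation. If $v_{i'}$ is the variable for $e_i-F_p(u,z)_i$, the equation for $v_i$ is $v_i=\max\{0,e_i-v_{i'}\}$. The sign condition holds. In any solution we have $0\le v_i\le e_i$, so the gates take their intended values, and $v_i=F_p(u,z)_i$. Hence $Z$ projects homeomorphically onto $W$, and we obtain $\zeta$ by evaluating the circuit at $(1/2,0,1)$.
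\end{proof}

In the games below, player 2 has columns $1,\dots,m$ for the variables of a system, and two columns $a_0,a_1$ for the parameter. For a mixed strategy $y$, put $\lambda=y_{a_0}+y_{a_1}$. Let $\hat\ell_j(y)$ be the linear form obtained from $\ell_j$ by replacing $v_i$ with $y_i$, replacing $p$ with $y_{a_1}$, and multiplying the constant term by $\lambda$. When $\lambda>0$, put
\[\pi(y)=(y_1/\lambda,\dots,y_m/\lambda,\ y_{a_1}/\lambda).\]
By the sign condition and induction on $j$, we can compute in polynomial time an integer $\Lambda$ such that for all $y\ge0$,
\begin{equation}\label{eq:bound}
y_j\le\max\{0,\hat\ell_j(y)\}\text{ for all }j\quad\Longrightarrow\quad y_1+\dots+y_m\le\Lambda\lambda.
\end{equation}

\begin{Thm}\label{thm:main}
Given $w$, we can compute in polynomial time a game $G_w$, a column $m$, and an equilibrium $\sigma_w$ such that $\NE(G_w)$ has a component $C$ with the following properties.
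\begin{enumerate}
\item If $w\in L$, then $\sigma_w\in C$, and $y_m\ge0.99$ on $C$. If $w\notin L$, then $\sigma_w\notin C$, and $y_m=0$ on $C$.
\item Under any solution concept satisfying \textup{(C)} and \textup{(D)}, all solutions of $G_w$ are included in $C$.
\item Every connected robust set is included in $C$. The index of $C$ is $1$, and all other components have index $0$.
\end{enumerate}
\end{Thm}
\begin{proof}
Take the system from Lemma~\ref{lem:span} with its bound $\Lambda$, and append a last equation
\[v_m=\max\{0,\ 100(\Lambda+1)(3-u)\}.\]
The lemma remains true for the extended system. On $Z^*$, we have $v_m\ge100(1+\sum_{j<m}v_j)$ if $w\in L$, and $v_m=0$ otherwise.

The game $G_w$ has rows $0,1,\dots,m,r_0,r_1$ and columns $1,\dots,m,a_0,a_1$. Against $(x,y)$, they earn the following payoffs, where $1\le j\le m$ and $i\in\{0,1\}$:
\[\begin{array}{c|ccc}
\text{row}&0&j&r_i\\\hline
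\text{payoff}&0&\hat\ell_j(y)-y_j&-1
\end{array}
\qquad\qquad
\begin{array}{c|cc}
\text{column}&j&a_i\\\hline
\text{payoff}&x_j&x_0+x_{r_i}
\end{array}\]
This is an imitation game, as in \cite{MT,Meh}, in which one column has been split in two. The tie between $a_0$ and $a_1$ is broken only by the strictly dominated rows $r_0,r_1$. Kohlberg and Mertens \cite{KM} used the same device to argue that solutions must be sets.

\begin{Cl}\label{cl:imit}
The map $(x,y)\mapsto\pi(y)$ takes $\NE(G_w)$ onto $Z$ and induces a bijection between their components.
\end{Cl}
\begin{proof}
Let $(x,y)$ be an equilibrium. Then $x_{r_0}=x_{r_1}=0$, so the best payoff of player 2 is $\max\{x_0,\dots,x_m\}>0$. If $y_j>0$, it follows that $x_j>0$. Row $j$ is then a best reply, and comparison with row $0$ gives $y_j\le\hat\ell_j(y)$. By \eqref{eq:bound}, $\lambda>0$. This in turn implies $x_0>0$, so the best payoff of player 1 is $0$. Thus $\hat\ell_j(y)\le y_j$ for all $j$, with equality when $y_j>0$. This means that $\pi(y)\in Z$.

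Conversely, for $(v,p)\in Z$ there is a unique mixed strategy $y$ with $\pi(y)=(v,p)$. The set of $x$ such that $(x,y)$ is an equilibrium is convex, and it contains the uniform distribution on $\{0\}\cup\{j:v_j>0\}$. Our map is therefore a continuous surjection between compact metric spaces with connected fibres. Such a map induces a bijection of components.
\end{proof}

Let $C$ be the component corresponding to $Z^*$, and $\sigma_w$ the equilibrium over $\zeta$ constructed in the claim. Since $y_m=v_m/(1+\sum_jv_j)$, we get (i).

For (ii), let $R$ be a solution and $i\in\{0,1\}$. Delete the dominated row $r_{1-i}$. Now column $a_{1-i}$ is weakly dominated by $a_i$, and we delete it too. By (D), $R$ includes a solution of the resulting game, so it contains a point with $y_{a_{1-i}}=0$, that is, with $p=i$. The image of $R$ in $Z$ therefore spans. By (C), $R\sset C$.

For (iii), let $\eta_{i,\delta}$ be the tremble with value $\delta$ at $r_i$ and $a_i$, and $0$ elsewhere. In an $\eta_{i,\delta}$-equilibrium with $\delta>0$, we have $x_{r_i}=\delta$ and $x_{r_{1-i}}=0$. So $a_{1-i}$ is not a best reply, and $y_{a_{1-i}}=0$. Every robust set must then meet the closed set $\{y_{a_{1-i}}=0\}$, for both values of $i$. If it is connected, it lies in $C$. In particular, the other components are not essential. Their index is thus $0$, which leaves index $1$ for $C$.
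\end{proof}

Theorems \ref{thm:mertens}, \ref{thm:upper}, and \ref{thm:main} together give our main result.

\begin{Cor}\label{cor:main}
The following hold for two-player games.
\begin{enumerate}
\item For every solution concept satisfying \textup{(E)}, \textup{(C)}, and \textup{(D)}, it is $\psp$-hard to find a profile within distance $0.49$ of a solution in the maximum norm.
\item It is $\psp$-complete to find an equilibrium that lies in a stable set. The same is true for a robust component, an essential component, and a component of nonzero index.
\item It is $\psp$-complete to decide whether the component of a given equilibrium includes a stable set, whether it is robust, and whether it has nonzero index.\qed
\end{enumerate}
\end{Cor}

\begin{Rem}
Stable payoffs are just as hard to approximate. Scale the payoffs of player 1 in $G_w$ into $[-1,1]$, and then add $1$ to all of them in column $m$. Best replies and dominance are unaffected. On $C$, player 1 now earns at least $0.99$ if $w\in L$, and $0$ otherwise.
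\end{Rem}

\section{Generic extensive games}\label{sec:generic}

The game $G_w$ is degenerate, as are the normal forms of most game trees. Stability is usually applied to trees with generic payoffs, however, and the ties in $G_w$ do not come from a tree. We now show that even very simple trees are hard for generic payoffs.

In an \emph{outside option game}, player 1 either plays $\out$, which ends the game, or chooses a row of a bimatrix game. In the latter case, player 2 chooses a column without seeing the row. The normal form has one extra row $\out$, along which both payoffs are constant. A \emph{$\rho$-perturbation} changes each payoff at each leaf of the tree by at most $\rho$.

\begin{Thm}\label{thm:generic}
Given $w$, we can compute in polynomial time outside option games $H_w$ and $H'_w$, a rational $\rho>0$, and a linear form $f(y)$ with the following properties.
\begin{enumerate}
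\item In every $\rho$-perturbation of $H_w$, all elements of all stable sets satisfy $f<0$ if $w\in L$, and $f>0$ if $w\notin L$.
\item In every $\rho$-perturbation of $H'_w$, some stable set consists of equilibria with $x_\out=1$ if $w\in L$, and no stable set contains such an equilibrium if $w\notin L$.
\end{enumerate}
\end{Thm}
\begin{proof}
The equilibria with $x_\out=1$ form a convex set. We will arrange that its undominated part lies close to a copy of $Z$.

Take the system from Lemma~\ref{lem:span}. The game $H_w$ has rows $\out,r_0,r_1$ and $j^+,j^-$, and columns $a_0,a_1$ and $j,\bj$, for $j=1,\dots,m$. Put
\[\mu=1-x_\out,\qquad\Delta_j(y)=y_j-y_\bj-\hat\ell_j(y),\qquad f(y)=y_1-3\lambda,\qquad c=\frac1{3m+1}.\]
Note that $f(y)=\lambda(u-3)$ at $\pi(y)$. With a number $\kappa>0$ to be chosen shortly, the payoffs are
\[\begin{array}{c|ccc}
\text{row}&\out&j^\pm&r_i\\\hline
\text{payoff}&0&\pm\Delta_j(y)-\kappa&-1
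\end{array}\]
\[\begin{array}{c|ccc}
\text{column}&j&\bj&a_i\\\hline
\text{payoff}&x_{j^-}-x_{j^+}-c\mu&x_{j^+}-x_{j^-}-c\mu&x_{r_i}
\end{array}\]
Both players get $0$ after $\out$. The game $H'_w$ is the same, except that row $r_0$ earns $f(y)$ instead of $-1$.

For $J\sset\{1,\dots,m\}$ and $t\ge0$, let $Y_J^t$ be the polytope of mixed strategies $y$ such that $y_\bj=0$ for $j\in J$, $y_j=0$ for $j\notin J$, and $|\Delta_j(y)|\le t$ for all $j$. The set $Y=\bigcup_JY_J^0$ is described by
\[y_j=\max\{0,\hat\ell_j(y)\},\qquad y_\bj=\max\{0,-\hat\ell_j(y)\}.\]
By \eqref{eq:bound}, $\lambda>0$ on $Y$. So $\pi$ is a homeomorphism of $Y$ onto $Z$, and we identify the two sets. Call the four linear forms $y_{a_0},y_{a_1},f,-f$ the \emph{tests}. By Lemma~\ref{lem:lp}, we can compute $\kappa>0$ such that for all $J,J'$ and all tests $g$:
\begin{itemize}
\item if $Y_J^{2\kappa}\cap Y_{J'}^{2\kappa}\ne\nul$, then $Y_J^0\cap Y_{J'}^0\ne\nul$;
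\item if $g\le2\kappa$ somewhere on $Y_J^{2\kappa}$, then $g\le0$ somewhere on $Y_J^0$.
\end{itemize}
Let $\theta=\min\{\kappa,c\}/3$ and $\rho=\theta/2$. By subtracting a constant from the payoffs of each player, we may assume that a $\rho$-perturbation leaves the payoffs after $\out$ at $0$ and changes the others by at most $\theta$. It then changes the payoff of any column against $x$ by at most $\theta\mu$. The next two claims apply to any such perturbation of $H_w$ or $H'_w$.

\begin{Cl}\label{cl:near}
Let $R$ be a nonempty connected set of equilibria at each of which $\out$ is a best reply and $y$ is undominated. Then there is a component $Z_R$ of $Z$ such that every test that is at most $2\kappa$ somewhere on $R$ is at most $0$ somewhere on $Z_R$.
\end{Cl}
\begin{proof}
Let $(x,y)\in R$. As $\out$ is a best reply, $|\Delta_j(y)|\le\kappa+\theta\le2\kappa$. In every row other than $\out$, the equal mixture of $j$ and $\bj$ earns at most $-c+\theta$, while $a_0$ earns at least $-\theta$, which is more. Since $y$ is undominated, $y_jy_\bj=0$. Thus the projection of $R$ to the second player is covered by the closed sets $Y_J^{2\kappa}$. It is connected, so the sets that it meets have a connected intersection graph. By the choice of $\kappa$, the corresponding $Y_J^0$ are nonempty and lie in a single component $Z_R$, which has the stated property.
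\end{proof}

\begin{Cl}\label{cl:ends}
Let $\eta_{i,\delta}$ be as in the proof of Theorem~\ref{thm:main}.
\begin{enumerate}
\item For all sufficiently small $\delta\ge0$, every $\eta_{i,\delta}$-equilibrium satisfies $x_{r_0}+x_{r_1}\ge c\mu$. If also $\mu>0$ and $x_{r_{1-i}}=0$, then $y_{a_{1-i}}=0$.
\item If $R$ is robust and $r_i$ is not a best reply at any point of $R$, then $y_{a_i}=0$ at some point of $R$.
\end{enumerate}
\end{Cl}
\begin{proof}
(i) A best reply of player 1 earns at least $0$. Hence $x_{j^+}>0$ implies $\Delta_j(y)>0$, and $x_{j^-}>0$ implies $\Delta_j(y)<0$. In particular, at most one of $j^+,j^-$ is used for each $j$.

Suppose $x_{r_0}+x_{r_1}<c\mu$. The rows $j^\pm$ then have total probability greater than $(1-c)\mu=3mc\mu$, so one of them has probability greater than $3c\mu$. Some column thus has unperturbed payoff greater than $2c\mu$, and every best reply of player 2 has unperturbed payoff greater than $(2c-2\theta)\mu>c\mu$. This excludes $a_0$ and $a_1$, so $\lambda=\delta$. It also shows that
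\[y_j>0\ \Rightarrow\ x_{j^-}>0\ \Rightarrow\ \Delta_j(y)<0,\qquad y_\bj>0\ \Rightarrow\ x_{j^+}>0\ \Rightarrow\ \Delta_j(y)>0.\]
Therefore $y_jy_\bj=0$, $y_j\le\max\{0,\hat\ell_j(y)\}$, and $y_\bj\le\max\{0,-\hat\ell_j(y)\}$. By \eqref{eq:bound}, all $y_j$ are $O(\delta)$, and then so are all $y_\bj$. For small $\delta$, the entries of $y$ cannot sum to $1$, a contradiction.

If $\mu>0$ and $x_{r_{1-i}}=0$, we now have $x_{r_i}\ge c\mu>2\theta\mu$. So $a_i$ earns strictly more than $a_{1-i}$, and $y_{a_{1-i}}=0$.

(ii) Otherwise $R$ has a neighbourhood on which $r_i$ is not a best reply and $y_{a_i}>0$. By (i), this neighbourhood contains no $\eta_{1-i,\delta}$-equilibrium for small $\delta>0$.
\end{proof}

To prove part (i) of the theorem, let $R$ be a stable set of a perturbation of $H_w$. The rows $r_0,r_1$ are strictly dominated, so $\mu=0$ on $R$ by Claim~\ref{cl:ends}(i) with $\delta=0$. By Theorem~\ref{thm:mertens}, Claim~\ref{cl:near} applies to $R$. By Claim~\ref{cl:ends}(ii), $Z_R$ spans, hence $Z_R=Z^*$. Using the tests $\pm f$ and Lemma~\ref{lem:span}, we conclude that
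\begin{equation}\label{eq:gap}
f<-2\kappa\text{ on }R\text{ if }w\in L,\qquad f>2\kappa\text{ on }R\text{ if }w\notin L.
\end{equation}

For part (ii), let $H'$ be a perturbation of $H'_w$, and first assume $w\in L$. Resetting the payoffs of player 1 in row $r_0$ to $-1$ gives a perturbation $H$ of $H_w$. Let $R$ be a stable set of $H$, witnessed by $X$. We have seen that $x_\out=1$ on $R$. By \eqref{eq:gap}, row $r_0$ has negative payoff in both games on a neighbourhood $U$ of $R$. Hence $H$ and $H'$ have the same $\eta$-equilibria in $U$, for every $\eta$. For small $\ep>0$ we have $X_\ep\sset T\times U$, and then $X_\ep$ witnesses that $R$ is stable in $H'$.

Now assume $w\notin L$, and suppose that a stable set $R$ of $H'$ contains a point with $\mu=0$. Observe that if $\out$ and $r_0$ are both best replies, then $|f|\le\theta$. Whenever Claim~\ref{cl:near} is applied to a set containing such a point, the resulting component has points with $u\le3$ and with $u\ge3$, so it meets $\{u=3\}$.

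If $\mu$ does not vanish on $R$, then by connectedness $R$ contains a point with $0<\mu<1$. At this point $\out$ is a best reply and $x_{r_1}=0$. By Claim~\ref{cl:ends}(i) with $\delta=0$, row $r_0$ is a best reply as well, and $y_{a_1}=0$. Claim~\ref{cl:near}, applied to this single point, gives a component of $Z$ that meets both $\{p=0\}$ and $\{u=3\}$. This contradicts Lemma~\ref{lem:span}.

So $\mu=0$ on $R$, and Claim~\ref{cl:near} applies to all of $R$. Row $r_1$ is never a best reply, hence $Z_R$ meets $\{p=0\}$ by Claim~\ref{cl:ends}(ii). It cannot also meet $\{u=3\}$, so $r_0$ is not a best reply anywhere on $R$. This has two consequences. First, $Z_R$ meets $\{p=1\}$, so that $Z_R=Z^*$. Second, $f\le\theta$ on $R$, so that $Z_R$ has a point with $u\le3$. Since $u\ge9/2$ on $Z^*$, we have a contradiction.
\end{proof}

Together with Theorem~\ref{thm:upper}(i), this yields:

\begin{Cor}\label{cor:generic}
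For outside option games, it is $\psp$-complete to find an element of a stable set, and to decide whether $\out$ is the outcome of such an element. The decision problem remains $\psp$-hard under the promise that the answer is the same for all sufficiently close payoffs.\qed
\end{Cor}

\section{Conclusion}\label{sec:concl}

Finding a strategically stable equilibrium of a two-player game is $\psp$-complete. Unless $\mathrm{NP}=\psp$, the problem is thus not reducible to finding a Nash equilibrium, nor to any other total search problem with efficiently verifiable solutions. No redefinition of stability can change this as long as it keeps (E), (C), and (D). On the other hand, any two of the three requirements can be met more cheaply. Single Nash equilibria satisfy (E) and (C), KM-stable sets satisfy (E) and (D) and are covered by Theorem~\ref{thm:km}, and (C) and (D) alone hold vacuously if there are no solutions.

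The lower bounds extend to more players by adding players with a single strategy. Our upper bounds rely on the polyhedral structure of bimatrix games, and we have not proved them for three or more players. The exact complexity of KM-stable sets also remains to be determined. Lastly, Corollary~\ref{cor:generic} concerns testing a given outcome and finding stable strategies. It does not settle how hard it is to find \emph{some} stable outcome of a generic extensive game, since in $H_w$ that outcome is always $\out$.

\end{document}
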